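\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\II}{\mathrm{II}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Prescribed Ricci curvature and stable minimal spheres]{The prescribed Ricci curvature problem on three-manifolds without stable minimal spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

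\begin{document}

\begin{abstract}
We prove that a metric of positive scalar curvature on a closed orientable three-manifold is a constant multiple of a Ricci tensor unless it admits a stable minimal two-sphere. No symmetry is assumed. The solution is unique up to scaling in a natural pinching class. For an arbitrary metric $T$, we prove a corresponding result for the equation $g+\tau\Ric_g=T$.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a Riemannian metric on a closed manifold $M$. In the form proposed by Hamilton~\cite{H84} and DeTurck~\cite{D85}, the prescribed Ricci curvature problem asks for a metric $g$ and a constant $c>0$ such that
\begin{equation}\label{PRC}
\Ric_g=cT.
\end{equation}
Local solutions always exist~\cite{D81}, while global ones never do when $c$ is large~\cite{DK}. On the two-sphere, the problem is solvable for every $T$. In higher dimensions, and outside K\"ahler geometry, the published global results known to us are of two kinds. Some apply the implicit function theorem near an Einstein or Ricci-parallel metric~\cite{H84,D85,De}. The others impose an ansatz, usually invariance under a large group; see the survey~\cite{BP}.

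The homogeneous theory shows what a general answer might look like. For naturally reductive metrics on compact Lie groups, Arroyo, Pulemotov and Ziller~\cite{APZ} found that solvability is governed by inequalities attached to subgroups. Pulemotov and Ziller~\cite{PZ} then showed that divergent Palais--Smale sequences on a homogeneous space are described by solutions on lower-dimensional orbits. This raises the question of what replaces these orbits when $T$ has no symmetry.

We show that, in dimension three, this role is played by stable minimal two-spheres. Our main result, Theorem~\ref{main}, is the following: \emph{if $T$ has positive scalar curvature and no stable minimal sphere, then \eqref{PRC} has a solution}. The solution satisfies
\begin{equation}\label{pinch}
|\Ric_g|^2<\tfrac12S_g^2,
\end{equation}
where $S_g$ is the scalar curvature, and it is the only such solution up to scaling. The hypotheses are automatic when $\Ric_T>0$. Our concern is the range beyond this pointwise condition, where solutions really do degenerate. Indeed, Example~\ref{ex_no} gives a metric of positive scalar curvature on $S^3$ which is a smooth limit of metrics covered by the theorem, but for which no solution satisfies~\eqref{pinch}. We make no claim about solutions that violate~\eqref{pinch}.

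We deduce the theorem from a result about arbitrary metrics $T$. It concerns the equation $g+\tau\Ric_g=T$, an implicit Euler step for the Ricci flow, which was studied perturbatively in~\cite{De} and in the K\"ahler setting in~\cite{Ru}. Theorem~\ref{general} shows that this equation is solvable whenever $\tau S_T>-6$, unless $T$ is already proportional to a Ricci tensor or has a stable minimal sphere of area at most $4\pi\tau$.

As in~\cite{H84,DK}, we use the fact that the identity $(M,g)\to(M,T)$ is harmonic. Section~\ref{prelim} proves two inequalities for harmonic maps whose singular values are the sides of a triangle. They are modelled on the formulas of Sampson~\cite{Sa} and Schoen--Yau~\cite{SY78} for maps between surfaces, and they involve the target only through its scalar curvature. Section~\ref{compact} shows that a divergent sequence of solutions produces a stable minimal sphere. Existence and uniqueness then follow by degree theory.

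\section{Preliminaries}\label{prelim}

In this section, we introduce admissible solutions and derive two estimates for them. Throughout, $M$ is a closed, connected, oriented three-manifold, and $T$ is a smooth Riemannian metric on $M$.

\subsection{Admissible solutions}

We consider the equation
\begin{equation}\label{eq}
\Ric_g+\eps g=h,\qquad h=cT,\quad c>0,\quad\eps\ge0.
\end{equation}
It is invariant under the rescaling $(g,\eps)\mapsto(ag,\eps/a)$. By the contracted Bianchi identity, the identity map $\phi\colon(M,g)\to(M,h)$ is harmonic. Let $s_1\ge s_2\ge s_3$ be the singular values of $d\phi$. Put $\lambda_i=s_i^2$, $\sigma=S_h\circ\phi$, and
\[
e=\lambda_1+\lambda_2+\lambda_3,\qquad J=s_1s_2s_3,\qquad P=e^2-2(\lambda_1^2+\lambda_2^2+\lambda_3^2).
\]
We call a solution \emph{admissible} if $P>0$. For $\eps=0$, this is~\eqref{pinch}. By Heron's formula, it means that the $s_i$ are the sides of a triangle, of area $\sqrt P/4$. If $\theta_i$ are the angles of this triangle, then
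\begin{equation}\label{triangle}
\frac{eP}{J^2}=4\sum\sin^2\theta_i\le9,\qquad\sum\cos\theta_i\le\frac32,\qquad3P\le e^2,
\end{equation}
with equality only in the equilateral case.

We use the same notation for any harmonic map $\phi\colon(X^3,g)\to(M,h)$ with $\Ric_g+\eps g=\phi^*h$. At a given point, choose orthonormal bases with $d\phi(e_i)=s_if_i$, and let $K_{ij}$ be the sectional curvature of $h$ on $f_i\wedge f_j$. The Bochner formula reads
\begin{equation}\label{bochner}
\Delta d\phi=d\phi\circ\Ric_g-\sum_jR^h(d\phi\,\cdot\,,d\phi\,e_j)\,d\phi\,e_j.
\end{equation}

A metric connection on $(M,g)$ has the form $D_XY=\nabla_XY+B(X)\times Y$ for an endomorphism $B$. Let $S_D$ be the scalar contraction of its curvature, and let $\sigma_2(B)=\frac12((\tr B)^2-\tr B^2)$. Then $S_g-S_D-2\sigma_2(B)$ is the divergence of $2\sum e_k\times B(e_k)$. Hence
\begin{equation}\label{conn}
\int_M(S_g-S_D)=2\int_M\sigma_2(B).
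\end{equation}

\subsection{The differential inequality}

\begin{proposition}\label{logP}
There is a universal constant $C_0$ such that, wherever $P>0$,
\begin{equation}\label{ineqP}
\Delta\log P\le4(e-\eps)-4(\sigma+6)\frac{J^2}P-\frac12\Big(|\nabla\log P|-C_0\frac{|\nabla d\phi|}{\sqrt e}\Big)_+^2.
\end{equation}
\end{proposition}

\begin{proof}
Write $h$ for $\phi^*h$. Put $C^a_{ij}=\la\nabla d\phi(e_i,e_j),f_a\ra$ and $\mu_i=e-2\lambda_i$. Then
\[
\nabla_kh_{ij}=s_iC^i_{jk}+s_jC^j_{ik},\qquad
(\Delta h)_{ii}=2\sum_{a,k}(C^a_{ik})^2+2\lambda_i\Big(\lambda_i-\eps-\sum_{j\ne i}K_{ij}\lambda_j\Big).
\]
We have $\sum\mu_i\lambda_i=P$ and $\sum\mu_i\lambda_i^2=eP-6J^2$. Also, $\mu_i+\mu_j=2\lambda_k$ for distinct $i,j,k$. Since $P=(\tr h)^2-2|h|^2$, it follows that
\begin{gather*}
\Delta P=4(e-\eps)P-4(\sigma+6)J^2+Q,\\
Q=2|\nabla e|^2-4|\nabla h|^2+4\sum_{a,i,k}\mu_i(C^a_{ik})^2.
\end{gather*}
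The form $Q$ splits as $Q_0+Q_1+Q_2+Q_3$, where
\[
Q_0=-8(s_1C^1_{23}+s_2C^2_{13}+s_3C^3_{12})^2\le0
\]
and $Q_i$ involves only the components $C^i_{aa}$ and $C^a_{ai}$.

Fix distinct $i,j,k$, and write $s=s_i$. Set $s_a'=C^a_{ai}$, and extend the prime to functions of $s_1,s_2,s_3$ by the chain rule. In particular, $P'=e_i(P)$. Put $x=C^i_{jj}-C^i_{kk}$ and $w=(\lambda_j-\lambda_k)/s$. Harmonicity gives $C^i_{jj}+C^i_{kk}=-s'$, and substitution yields
\begin{align*}
Q_i={}&-2s^2x^2-4s^2xw'+2(e')^2+(4\mu_i-18s^2)(s')^2+4ss'(\lambda_j+\lambda_k)'\\
&+8(\lambda_k-3\lambda_j)(s_j')^2+8(\lambda_j-3\lambda_k)(s_k')^2.
\end{align*}
Factor $P=AB$, with $A=(s_j+s_k)^2-s^2$ and $B=s^2-(s_j-s_k)^2$. Comparing coefficients of the quadratic monomials in $x,s',s_j',s_k'$, we find
\[
Q_i=-2s^2(x+w')^2+2A'B'+2P'\frac{s'}s-2P\Big(\frac{s'}s\Big)^2.
\]
Therefore,
\[
\Big(\frac{P'}P\Big)^2-\frac{Q_i}P\ge\Big(\frac{A'}A-\frac{s'}s\Big)^2+\Big(\frac{B'}B-\frac{s'}s\Big)^2.
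\]
The right-hand side dominates both $\frac12(P'/P-2s'/s)^2$ and $\frac12(P'/P-2A'/A)^2$. For $i=1,2$, use the first bound and $s>s_1/2$. For $i=3$, use the second and $A\ge\frac34(s_1+s_2)^2$. Summing over $i$ gives~\eqref{ineqP}.
\end{proof}

\begin{corollary}\label{minP}
For an admissible solution of \eqref{eq}, we have $(e-\eps)P\ge(\sigma+6)J^2$ at every minimum point of $P$. In particular, $c\ge\frac13\min S_T$.
\end{corollary}

The second assertion holds because~\eqref{triangle} forces $\sigma\le3$ at such a point.

\subsection{The volume estimate}

\begin{proposition}\label{volume}
If $\sigma\ge-6$, then every admissible solution of \eqref{eq} satisfies
\[
\eps^{3/2}\vol_g(M)\le3^{3/2}\vol_h(M).
\]
\end{proposition}

\begin{proof}
Let $O$ be the isometric factor in the polar decomposition of $d\phi$. Let $D=\nabla+B\times$ be the pullback by $O$ of the Levi-Civita connection of $h$, so that $S_D=2\sum_{i<j}K_{ij}s_is_j$. Put $B_{kj}=\la B(e_k),e_j\ra$, $F=\la O,d\phi\ra=\sum s_i$, and $t_j=F-s_j$. Since $\nabla d\phi$ is symmetric and trace-free, we have, for cyclic $(i,j,k)$,
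\begin{equation}\label{Brel}
e_i(F)=t_kB_{jk}-t_jB_{kj},\qquad\sum_at_aB_{aa}=0.
\end{equation}
Differentiating $dF=\la O,\nabla d\phi\ra$ and using~\eqref{bochner}, we obtain
\[
\Delta F=\sum_{j,k}t_jB_{kj}^2+\sum_is_i(\lambda_i-\eps)-\sum_{i<j}K_{ij}s_is_j(s_i+s_j).
\]
Now combine $\int\Delta\log F=0$ with~\eqref{conn}. As $S_g=e-3\eps$ and $s_i(e-2\lambda_i)=2J\cos\theta_i$, the result is
\[
0=\int_M\bigg[\frac q{F^2}+\frac\eps2+\frac JF\Big(\frac\sigma2-\sum\cos\theta_i\Big)\bigg],
\]
where $q=F\sum t_jB_{kj}^2-|\nabla F|^2+F^2\sigma_2(B)$. By~\eqref{Brel},
\[
q=\sum_{\rm cyc}\big(t_ks_kB_{jk}^2+t_js_jB_{kj}^2-2s_js_k\cos\theta_i\,B_{jk}B_{kj}\big)-F\sum_{\rm cyc}s_iB_{jj}B_{kk}.
\]
The first sum is nonnegative, because $t_k\ge s_j$ and $t_j\ge s_k$. The quadratic form $\sum_{\rm cyc}s_ib_jb_k$ has signature $(+,-,-)$ and is positive on $(1,1,1)$. The second relation in~\eqref{Brel} says that $(B_{11},B_{22},B_{33})$ is orthogonal to $(1,1,1)$ for this form. Hence $q\ge0$. Using~\eqref{triangle} and $F\ge3J^{1/3}$, we conclude that
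\[
\eps\vol_g(M)\le9\int_M\frac JF\le3\int_MJ^{2/3}\le3\vol_h(M)^{2/3}\vol_g(M)^{1/3}.\qedhere
\]
\end{proof}

\section{The compactness theorem}\label{compact}

By a \emph{minimal sphere} we mean a minimal immersion of $S^2$ which is an embedding or a double cover of an embedded projective plane. It is \emph{stable} if $-\Delta-V\ge0$ on $S^2$, where $V=\Ric(\nu,\nu)+|\II|^2$.

\begin{theorem}\label{cpt}
Let $0<c_0<c_1$. Suppose that $S_T>-6c_0$ and that $(M,T)$ has no stable minimal sphere of area at most $4\pi/c_0$. Then the set of admissible solutions $(g,\eps,c)$ of \eqref{eq} with $c\in[c_0,c_1]$ and $\max(e+\eps)=1$ is compact in the smooth topology.
\end{theorem}

The proof requires several lemmas. In this section, $c\in[c_0,c_1]$, so $\sigma+6$ has a positive lower bound.

\subsection{Limits of solutions}

\begin{lemma}\label{local}
Suppose an admissible solution satisfies $e+\eps\le r^{-2}$ on the $g$-ball $B(x,r)$. Then $r^{j+1}|\nabla^jd\phi|\le C_j$ on $B(x,r/2)$ for all $j$. If also $e(x)\ge\delta r^{-2}$, then the injectivity radius at $x$ is at least $\delta'r$, where $\delta'>0$ depends only on $\delta$ and $h$.
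\end{lemma}

\begin{proof}
We may assume $r=1$. The curvature of $g$ is bounded, since the dimension is three. Pull everything back by the exponential map, and use harmonic coordinates there. The Ricci equation and the harmonic map equation form an elliptic system, and bootstrapping gives the first assertion.

For the second, note that $s_2(x)>s_1(x)/2$ is bounded below. So, in suitable coordinates on a box of definite size about $0\in T_xM$, the map $\phi\circ\exp_x$ has the form $(y_1,y_2,z)\mapsto(y_1,y_2,t(y,z))$. Since $J\ne0$, we have $\partial t/\partial z\ne0$. Thus this map, and hence $\exp_x$, is injective on the box.
\end{proof}

A \emph{limit} is a connected, possibly incomplete, Riemannian three-manifold $(X,g)$ with a map $\psi\colon X\to M$ that arises as follows. There are admissible solutions $(g_k,\eps_k,c_k)$ with $(\eps_k,c_k)\to(\eps,c)$, and embeddings $\phi_k$ into $M$ of open sets exhausting $X$, such that $\phi_k^*g_k\to g$ and $\phi_k\to\psi$ smoothly on compact sets. Then $\psi$ is harmonic, $\Ric_g+\eps g=\psi^*h$, $P\ge0$ and $\int_XJ\le\vol_h(M)$. We extract limits by Lemma~\ref{local} and the Cheeger--Gromov theorem, passing to subsequences without comment.

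Put $W=\{d\psi\ne0\}$. The form $d\psi$ solves a Dirac equation. If $\psi$ is non-constant, it follows that $d\psi$ vanishes only to finite order and that $X\setminus W$ has locally finite one-dimensional Hausdorff measure~\cite{Ba}. In particular, $W$ is connected and its complement has zero capacity.

\begin{lemma}\label{dich}
On a limit, either $P>0$ everywhere, or $P\equiv J\equiv0$.
\end{lemma}

We call the limit \emph{nondegenerate} in the first case and \emph{degenerate} in the second.

\begin{proof}
Applying~\eqref{ineqP} to the approximating solutions, we see that
\[
\Delta P^{1/4}\le\big(e+C|\nabla d\psi|^2/e\big)P^{1/4}
\]
holds weakly on $W$. Suppose $P$ vanishes somewhere but not identically. Choose a small ball on which $P>0$, with a zero $x_0$ of $P$ on its boundary. In normal coordinates about $x_0$, this ball contains a truncated cone with vertex $x_0$ whose directions stay away from the zeros of the leading Taylor term of $d\psi$. On this cone, $|\nabla d\psi|^2/e\le C|x|^{-2}$. The weak Harnack inequality, applied along a dyadic chain of balls, gives $P\ge|x|^m$ on the axis near $x_0$, for some $m$.

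Thus some iterated derivative of $P$ in a fixed direction is nonzero at $x_0$. Consequently, the functions $\log P_k$ are bounded in $L^1$ near $x_0$. By~\eqref{ineqP}, $\Delta(-\log P_k)\ge-C$. The local maximum principle then bounds $-\log P_k(x_0)$ from above, contradicting $P(x_0)=0$.

Now suppose $P\equiv0$. Multiply~\eqref{ineqP} by $\chi^2$, where $\chi$ has compact support in $W$, and integrate by parts. This gives $\int\chi^2J_k^2/P_k\le C$. Hence $J\equiv0$.
\end{proof}

\subsection{Degenerate limits}

On a degenerate limit, $s_3=0$ and $\lambda_1=\lambda_2=:\lambda$. The local structure is that of a harmonic morphism with one-dimensional fibres; cf.~\cite{BW}. On $W$, let $U$ be a unit vector spanning $\ker d\psi$, so that $\psi^*h=\lambda(g-U\otimes U)$. The Bianchi identity and $\mathcal L_U\psi^*h=0$ give functions $a,b$ with
\[
\nabla_UU=0,\qquad\nabla_YU=aY+b\,U\times Y\quad(Y\perp U),\qquad U\lambda=-2a\lambda.
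\]
The function $b$ does not depend on the sign of $U$. The equation $\Ric_g(U)=-\eps U$ and the identity $\dv\curl U=0$ become
\begin{equation}\label{sachs}
Ua=b^2-a^2+\tfrac\eps2,\qquad Ub=-2ab,\qquad\nabla a-(Ua)U=\nabla b\times U.
\end{equation}
We call the integral curves of $U$ \emph{fibres}. They are geodesics. Along a fibre, the first two equations integrate to
\begin{equation}\label{fibre}
a+ib=\frac{\dot y}y,\qquad\lambda(t)=\frac{\lambda(0)}{|y(t)|^2},\qquad\text{where}\quad\ddot y=\tfrac\eps2y,\quad y(0)=1.
\end{equation}
So a fibre cannot reach $X\setminus W$ in finite time. Moreover, the flow of $U$ has Jacobian $|y|^2$.

\begin{lemma}\label{split}
Let $X$ be a complete degenerate limit with $\psi$ non-constant. If $\eps>0$, then $X$ has infinite volume. If $\eps=0$, then $U$ extends to a parallel line field on $X$.
\end{lemma}

\begin{proof}
All fibres are complete, and $y$ never vanishes. We have $y(t)+y(-t)=2\cosh(t\sqrt{\eps/2})$. Integrate $|y(t)|^2+|y(-t)|^2$ over the double cover of $W$ on which $U$ is a vector field. This gives $\vol W\ge\cosh^2(t\sqrt{\eps/2})\vol W$, which proves the first assertion.

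Let $\eps=0$. Then $y=1+(a(0)+ib(0))t$, so $a=0$ wherever $b=0$. Equations~\eqref{sachs} and $\curl U=2bU$ imply $\nabla b=-\curl(aU)$. Hence $b$ is harmonic on $W$.

If $b$ changed sign, Hopf's lemma would provide a surface on which $b=0$ and $\nabla b\ne0$. On it, $a=0$, so $\nabla a$ is parallel to $\nabla b$. But there \eqref{sachs} gives $Ub=0$ and $\nabla a=\nabla b\times U$, a contradiction.

Thus, unless $b\equiv0$, the function $|b|$ is positive and harmonic on $W$. It then extends to a positive superharmonic function on $X$. Since $\Ric_g\ge0$, Laplacian comparison yields $|b|\ge C^{-1}(1+d)^{-1}$, where $d$ is the distance from a point. This is impossible, because $b=O(t^{-2})$ along a fibre. Therefore $a\equiv b\equiv0$. The bounded tensor $U\otimes U$ is parallel outside a set of zero capacity, and so it extends to a parallel tensor.
\end{proof}

We will meet two kinds of degenerate limits with $\eps=0$ and $\psi$ non-constant.
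\begin{itemize}
\item \emph{Cylinders.} Here $X$ is complete. Let $N$ be a leaf of $U^\perp$. Its Gauss curvature is $\lambda$, and $X$ is covered by the product $\R\times\widetilde N$.
\item \emph{Cones.} Here $X=(0,\infty)\times N$ with $g=dr^2+r^2g_N$ and $U=\partial_r$, and $N$ is a two-sphere. We identify $N$ with $\{r=1\}$. Its Gauss curvature is $1+\lambda$.
\end{itemize}

\begin{lemma}\label{sphere}
On a cylinder or a cone, $\lambda>0$. After possibly adding a point to $N$ or passing to a double cover, $\psi|_N$ is a minimal sphere $\Sigma$ of $h$-area at most $4\pi$.
\end{lemma}

\begin{proof}
The map $\psi|_N$ is harmonic and weakly conformal, with area $\int_N\lambda$. By the theorems of Gauss--Bonnet, Cohn-Vossen and Huber, $N$ is conformally $S^2$, $\R P^2$ or $\mathbb C$, and the area of its universal cover is at most $4\pi$. In the last case, $\psi$ extends smoothly over infinity~\cite{SU}. We obtain a branched minimal sphere.

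On compact subsets of $N$, the map $\psi$ is a smooth limit of embeddings. Near a branch point, possibly the added one, the projection of $\psi$ to the tangent plane is an $m$-fold branched covering with $m\ge2$. The preimage of a small circle is then a closed curve covering that circle $m$ times, and this persists for the approximating embeddings. We would obtain an embedded closed curve winding $m$ times around $S^1\times\R$, which is impossible. So there are no branch points.

Finally, two minimal sheets which meet without coinciding cross transversally nearby. This too is impossible for a limit of embeddings. Hence the sphere covers an embedded surface.
\end{proof}

\subsection{Stability}

The smallest singular value of the approximating solutions, suitably normalised, resembles a positive Jacobi field on $\Sigma$. It is coupled, however, to the difference of the other two singular values, and we must treat the resulting system.

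\begin{lemma}\label{stable}
On a cylinder, $\Sigma$ is stable. On a cone, $\Sigma$ is stable provided that the cone is approximated by solutions with $P>0$ and with the following property: there are points $x_k$ converging to a point of $N$ such that, on each compact subset of $\{r<1\}$, we have $rs_3\le2s_3(x_k)$ for large $k$.
\end{lemma}

\begin{proof}
In the case of a cylinder, we work on $\R\times\widetilde N$ and write $N$ for $\widetilde N$. Thus $a=0$ or $a=1/r$ in the limit, and $b=0$.

\emph{Step 1: the linearised system.} For an approximating solution, put $U=e_3$, $\nu=f_3$ and $s=s_3$. The differential $d\phi$ is block diagonal, with blocks $s$ and $E\colon U^\perp\to\nu^\perp$. Give both plane bundles the projected connections, and orient them so that $\det E>0$. Denote the complex-linear and antilinear parts of a map by the superscripts $\pm$. At each point, identify the two planes so that $E^+=\ell>0$. Put $\Psi=E^-$ and $Z=(s,\Psi)$. Since $\sqrt2|\Psi|=s_1-s_2$, admissibility means
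\begin{equation}\label{Zcone}
\sqrt2\,|\Psi|<s.
\end{equation}
Let $\xi=\nabla U$ and $\eta=\nabla\nu$. The diagonal blocks of $\Delta d\phi$ are
\begin{equation}\label{blocks}
\Delta s+2\la E\xi,\eta\ra-s(|\xi|^2+|\eta|^2),\qquad
\Delta E+2s\eta\xi^T-E\xi\xi^T-\eta\eta^TE.
\end{equation}

We now use that $\nabla d\phi$ is symmetric and trace-free. This gives, first,
\[
s\xi(U)-E^T\eta(U)=\nabla s-(Us)U,\qquad E\xi(U)-s\eta(U)=\dv E=2\dv\Psi,
\]
where the divergences are traces over $U^\perp$. So $\xi(U)$ and $\eta(U)$ are $O(|\nabla Z|)$, and they contribute only quadratic terms to~\eqref{blocks}. From now on, we restrict $\xi$ and $\eta$ to $U^\perp$. Writing a prime for $\nabla_U$, the remaining relations give
\[
E\xi=s\eta-E',\qquad(E^T\eta)^+=\tfrac12s'+s\xi^+.
\]
Hence $\xi^-$ and $\eta^+$ are $O(|Z|+|\nabla Z|)$. Also, $\xi^+\to a$, and $\eta^-$ tends to a symmetric trace-free map $H$ with $|H|^2=\lambda|\II|^2$. Let $\approx$ denote equality up to $o(1)(|Z|+|\nabla Z|)$. Then
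\[
\ell\xi^-\approx sH-\Psi'-a\Psi,\qquad\ell\eta^+\approx\tfrac12s'+as-\Psi H,
\]
and therefore
\begin{align*}
\la E\xi,\eta\ra&\approx as'+2a^2s+s|H|^2-\la H,\Psi'+a\Psi\ra,\\
(E\xi\xi^T)^-&\approx2asH-2a\Psi'-a^2\Psi,\\
(\eta\eta^TE)^-&\approx(s'+2as)H-\tfrac12|H|^2\Psi.
\end{align*}
By~\eqref{bochner}, the first block in~\eqref{blocks} is $\approx-\lambda\Ric_h(\nu,\nu)s$, and the antilinear part of the second is $\approx\lambda(3+K_{12})\Psi$. Let $K=K_{12}-\frac12|\II|^2$ be the Gauss curvature of $\Sigma$ in $(M,h)$. We arrive at
\begin{equation}\label{lin}
\begin{aligned}
\Delta s+2as'+(2a^2+\lambda V)s&\approx2\la H,\Psi'+a\Psi\ra,\\
\Delta\Psi+2a\Psi'+(a^2-\lambda(3+K))\Psi&\approx(s'+2as)H.
\end{aligned}
\end{equation}

\emph{Step 2: passage to the limit.} We claim that $|\nabla Z|\le Cs$ on compact sets, with $C$ depending only on local bounds for the geometry. Otherwise, pick points where $|\nabla Z|/s$ is locally almost maximal, rescale so that this ratio equals one, and normalise so that $s=1$ there. By~\eqref{lin}, we obtain in the $C^1$ limit a non-constant harmonic $Z$ on $\R^3$ with $\sqrt2|\Psi|\le s$. This contradicts Liouville's theorem.

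Consequently, after division by the value of $s$ at a base point, $Z$ converges to a solution of the exact linear system with $s>0$. On a cone, use the base points $x_k$, and put $z=\log r$, $(u,\Phi)=rZ$ and $\alpha=1$. On a cylinder, let $z$ be the linear coordinate, and put $(u,\Phi)=Z$ and $\alpha=0$. With $\lambda$ and $H$ evaluated on $N$, the system becomes
\begin{equation}\label{lin2}
\begin{aligned}
u_{zz}+\alpha u_z+\Delta_Nu+\lambda Vu&=2\la H,\Phi_z\ra,\\
\Phi_{zz}+\alpha\Phi_z+\Delta_N\Phi-(\alpha+\lambda(3+K))\Phi&=(u_z+\alpha u)H.
\end{aligned}
\end{equation}
The solution $Y=(u,\Phi)$ satisfies $\sqrt2|\Phi|\le u$ by~\eqref{Zcone}. It also satisfies $|\nabla Y|\le Cu$, locally on $N$ and uniformly in $z$. On a cone, $u$ is bounded for $z<0$.

\emph{Step 3: an exponential solution.} Fix $y_0\in N$, and put
\[
m(t)=u(-t,y_0),\qquad\gamma=-\limsup_{t\to\infty}t^{-1}\log m(t).
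\]
Since $\log m$ is Lipschitz, $\gamma$ is finite. On a cone, $\gamma\ge0$. For $\beta>\gamma$, the integral $I(L)=\int_0^Le^{\beta t}m(t)\,dt$ tends to infinity, at exponential rate at most $\beta-\gamma$. We can thus choose $L$ with $m(0)+e^{\beta L}m(L)\le2(\beta-\gamma)I(L)$. Define
\[
Y^\beta(z,\cdot)=\frac1{I(L)}\int_0^Le^{\beta t}\,Y(z-t,\cdot)\,dt.
\]
This solves~\eqref{lin2}, obeys the same two inequalities as $Y$, and has $u^\beta(0,y_0)=1$. Moreover,
\[
\partial_zY^\beta-\beta Y^\beta=I(L)^{-1}\big(Y(z,\cdot)-e^{\beta L}Y(z-L,\cdot)\big),
\]
which tends to zero locally uniformly as $\beta\downarrow\gamma$. In the limit we obtain a solution $e^{\gamma z}(u,\Phi)$, where $u>0$ and $\Phi$ now live on $N$ and $\sqrt2|\Phi|\le u$.

\emph{Step 4: a positive supersolution.} Put $\kappa=1$ on a cylinder and $\kappa=\gamma/(\gamma+1)$ on a cone. Let $q=u^2-2\kappa|\Phi|^2\ge0$. Since $\kappa(\gamma+\alpha)=\gamma$, the coupling terms in~\eqref{lin2} cancel in the combination
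\[
u\Delta_Nu-2\kappa\la\Phi,\Delta_N\Phi\ra=-(\gamma^2+\alpha\gamma+\lambda V)q-2\kappa\big(\alpha+\lambda(3+K+V)\big)|\Phi|^2.
\]
The Gauss equation gives $3+K+V=\frac12(\sigma+6+|\II|^2)>0$.

At a zero of $q$, the derivatives of $(u,\Phi)$ would be orthogonal to the null vector $(u,\Phi)$ for the Lorentzian form $q$. They would thus have nonpositive norm, and we would get $\Delta_Nq<0$ at a minimum. So $q>0$. As $\sqrt q$ is a concave function of $(u,\Phi)$, it follows that $\Delta_N\sqrt q\le-\lambda V\sqrt q$. Thus the Jacobi operator of $\Sigma$ has a positive supersolution off at most one point. A point has zero capacity, so $\Sigma$ is stable.
\end{proof}

\subsection{Proof of Theorem \ref{cpt}}

A sphere of $h$-area at most $4\pi$ has $T$-area at most $4\pi/c_0$. By Lemmas~\ref{split}--\ref{stable}, no limit is therefore a cylinder.

\emph{Step 1: small volume implies regularity.} There are $\delta,C_1>0$ such that every admissible solution satisfies
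\begin{equation}\label{epsreg}
e(x)\le C_1r^{-2}\qquad\text{whenever}\qquad\eps r^2\le1,\quad\int_{B(x,r)}J<\delta.
\end{equation}
Otherwise, point picking and Lemma~\ref{local} would give a complete limit with $\eps=0$, $J\equiv0$ and $e=1$ at the base point. By Lemma~\ref{dich}, this would be a cylinder. Estimate~\eqref{epsreg} passes to relatively compact balls in limits.

Now take a sequence $(g_k,\eps_k,c_k)$ as in the theorem. It suffices to find a compact nondegenerate limit without rescaling. Indeed, $\psi$ is then a local diffeomorphism and a limit of diffeomorphisms. So it is a diffeomorphism, and $g_k\to(\psi^{-1})^*g$.

\emph{Step 2: the case $\eps_k\to\eps>0$.} Let $x_k$ minimise $P_k$. Corollary~\ref{minP} gives $e(x_k)>\eps_k$, so there is a complete limit based at $x_k$ with $\psi$ non-constant. It has finite volume by Proposition~\ref{volume}. By Lemma~\ref{split}, it is nondegenerate. Hence $P_k$, and with it $e$, is bounded below on all of $M$. Lemma~\ref{local} bounds the injectivity radius below, and the volume bound then bounds the diameter. So the limit is compact.

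\emph{Step 3: the case $\eps_k\to0$.} Let $p_k$ maximise $e$, and let $X_0$ be a complete limit based at $p_k$. It is not a cylinder, so it is nondegenerate and has $\Ric>0$. Suppose it is noncompact. The remaining steps derive a contradiction.

Since $\int_{X_0}J<\infty$, estimate~\eqref{epsreg} shows that the curvature of $X_0$ decays quadratically. We use two known theorems. A complete noncompact three-manifold with $\Ric>0$ is diffeomorphic to $\R^3$~\cite{SY82}. A complete metric on $\R^3$ minus a ball, with $\Ric\ge0$ and quadratic curvature decay, has cubic volume growth~\cite{Re}. As $X_0$ is not flat, the limit $v_1$ of $R^{-3}\vol B(p,R)$ on $X_0$ therefore satisfies $0<v_1<4\pi/3$.

Put $v_0=4\pi/(3+6C_1)$, and fix $0<v<\min\{v_0,v_1\}$. Let $R_k$ be the smallest radius with $\vol B(p_k,R_k)=vR_k^3$. Then $R_k\to\infty$, and $\eps_kR_k^2$ is bounded by Proposition~\ref{volume}. So $(M,R_k^{-2}g_k,p_k)$ converges to a noncollapsed Ricci limit space $(\overline X,o)$. The measures $J\,d\!\vol$ have bounded mass, so their limit has finitely many atoms of mass at least $\delta$. By~\eqref{epsreg}, the convergence is smooth on the complement $X$ of a finite set containing $o$. Also,
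\begin{equation}\label{volv}
\vol B(o,1)=v.
\end{equation}

\emph{Step 4: tangent cones.} By~\eqref{epsreg}, we have $e\le4C_1d^{-2}$ near any point of $\overline X\setminus X$, where $d$ is the distance to that point. Tangent cones of $\overline X$ are metric cones with connected cross-sections~\cite{CC}. By Lemma~\ref{local}, the convergence to them is smooth away from the vertex. It follows that $X$ is connected, and that $X$ and the punctured tangent cones are limits in our sense.

Consider a tangent cone at $o$, with cross-section $N$. Since $\Ric(\partial_r,\partial_r)=0$, we have $d\psi(\partial_r)=0$, so this limit is degenerate. The surface $N$ is orientable and has curvature $1+\lambda\le1+2C_1$. Hence it is a sphere. The Gauss--Bonnet and Bishop--Gromov theorems give
\[
v_0\le\tfrac13|N|\le v_1<\tfrac{4\pi}3.
\]
In particular, $\lambda\not\equiv0$, and Lemma~\ref{sphere} applies.

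\emph{Step 5: $X$ is degenerate.} Suppose not, and let $d$ be the distance to $o$. The positive function $d\cdot s_3$ tends to zero at $o$, because all tangent cones are degenerate. Let $x_j$ maximise it on the closed ball of radius $1/j$. Rescaling by $d(x_j)$, we obtain a cone that satisfies the condition of Lemma~\ref{stable}. This produces a stable minimal sphere of $h$-area at most $4\pi$, contrary to our assumption.

\emph{Step 6: the contradiction.} Choose scales $r_j\to0$ that define a tangent cone at $o$. Let $N_j\subset X$ be the surfaces corresponding to $N$. Then $|N_j|=(|N|+o(1))r_j^2$. Along $N_j$, the vector $U$ is asymptotic to the outer normal, and $a=(1+o(1))/r_j$. Follow the fibres outward from $N_j$. By~\eqref{fibre}, $|y(t)|\ge1+a(0)t$.

For large $j$, no such fibre meets $N_j$ again. Indeed, fix a large $L$. Up to time $Lr_j$, the fibre is almost radial. After that time, $\lambda=\lambda(0)/|y|^2$ is smaller than $\min_{N_j}\lambda$; here we use that $\lambda>0$ on $N$. Since only one fibre passes through each point of $W$, the fibres sweep out their union injectively.

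Almost none of them ends at a point $o'\in\overline X\setminus X$. Otherwise, their final segments would give $\vol B(o',\rho)\ge C^{-1}\rho$ for small $\rho$, contradicting Bishop's inequality. Integrating the Jacobian $|y|^2$ over $0\le t\le1-2r_j$ and letting $j\to\infty$, we obtain
\[
\vol B(o,1)\ge\tfrac13|N|\ge v_0>v.
\]
This contradicts~\eqref{volv}. Hence $X_0$ is compact, and the theorem follows.\qed

\section{The prescribed Ricci curvature problem}

We now turn the compactness theorem into an existence result that applies to every metric $T$.

\subsection{The fixed point index}

Let $\overline\nabla$ be the Levi-Civita connection of $T$. Following DeTurck, put $w^k=g^{ij}(\Gamma(g)^k_{ij}-\Gamma(T)^k_{ij})$ and
\[
\mathcal E(g)=\Ric_g-\tfrac12\mathcal L_wg=-\tfrac12g^{ij}\overline\nabla_i\overline\nabla_jg+\mathcal Q(g).
\]
Here $\mathcal Q(g)$ is the sum of a term quadratic in $\overline\nabla g$ and a term linear in the curvature of $T$. If $\mathcal E(g)+\eps g=cT$, the Bianchi identity gives
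\[
\la\Delta w,w\ra=cT(w,w)+\eps|w|^2-\tfrac12w(|w|^2).
\]
So $w=0$ by the maximum principle. Thus $\mathcal E(g)+\eps g=cT$ is equivalent to~\eqref{eq}. The same argument shows that the linearisations of the two equations at a solution are equivalent.

For a metric $g$ of class $C^{1,1/2}$, let $\mathcal F_c(g)$ be the solution $k$ of
\[
k-\tfrac12g^{ij}\overline\nabla_i\overline\nabla_jk=cT-\mathcal Q(g).
\]
By the maximum principle and Schauder theory, $\mathcal F_c$ is well defined, continuous and locally compact. Its fixed points are smooth, and they are the solutions of~\eqref{eq} with $\eps=1$. When the admissible fixed points form a compact set, let $i(c)$ be its Leray--Schauder index.

\begin{lemma}\label{large}
For large $c$, we have $i(c)=1$, and \eqref{eq} has no solution with $\eps=0$.
\end{lemma}

\begin{proof}
At a maximum of $e$, formula~\eqref{bochner} gives $e^2/3-\eps e\le Ce^2/c$. This excludes $\eps=0$. For $\eps=1$, it shows that $e\le3+o(1)$ as $c\to\infty$. At a minimum of $P$, Corollary~\ref{minP} gives
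\[
\frac{e-1}e\cdot\frac{eP}{J^2}\ge6-o(1).
\]
By~\eqref{triangle}, all $\lambda_i$ tend to $1$ at this point. Hence $P\ge3-o(1)$ everywhere, and all $\lambda_i$ tend to $1$ uniformly.

Measure local H\"older norms with $h=cT$. The derivative bounds of Lemma~\ref{local} are uniform as $c\to\infty$. So $\|g-h\|_{C^{1,1/2}}\to0$, uniformly over the admissible fixed points. On the ball $\|g-h\|_{C^{1,1/2}}\le\rho$, we have $\|\mathcal F_c(g)-h\|_{C^{1,1/2}}\le C(\rho^2+1/c)$. For small $\rho$ and large $c$, this ball consists of metrics with $P>0$ and is mapped into its interior. Therefore $i(c)=1$.
\end{proof}

\subsection{The existence theorem}

\begin{theorem}\label{general}
Let $T$ be any Riemannian metric on $M$, and let $\tau>0$ satisfy $\tau S_T>-6$. Then at least one of the following holds.
\begin{enumerate}
\item There is a metric $g$ with $g+\tau\Ric_g=T$ and $2|T|_g^2<(\tr_gT)^2$.
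\item There is a metric $g$ satisfying \eqref{PRC} and \eqref{pinch} for some $c\ge1/\tau$.
\item $(M,T)$ contains a stable minimal sphere of area at most $4\pi\tau$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose (2) and (3) fail. Apply Theorem~\ref{cpt} with $c_0=1/\tau$ and $c_1$ large. On the compact set it provides, $\eps$ is positive, hence bounded below. So the admissible solutions with $\eps=1$ and $c\in[c_0,c_1]$ form a compact set. Homotopy invariance and Lemma~\ref{large} give $i(c_0)=1$. If $g'$ is an admissible fixed point of $\mathcal F_{c_0}$, then $g=\tau g'$ satisfies~(1).
\end{proof}

\begin{remark}
If $T$ has nonpositive sectional curvature, then (2) and (3) are impossible. Thus (1) holds whenever $\tau S_T>-6$.
\end{remark}

\section{The case where the scalar curvature is positive}

When $S_T>0$, alternative (1) fails for large $\tau$. This leads to our main result.

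\begin{theorem}\label{main}
Suppose $T$ has positive scalar curvature and $(M,T)$ contains no stable minimal sphere. Then there exist a metric $g$ and a constant $c>0$ such that
\[
\Ric_g=cT,\qquad|\Ric_g|^2<\tfrac12S_g^2.
\]
The pair $(g,c)$ with these properties is unique up to scaling of $g$.
\end{theorem}

The uniqueness assertion requires the following lemma. The choice of gauge in its proof is a linearised form of the harmonic spinor arguments of Witten~\cite{Wi} and Llarull~\cite{Ll}.

\begin{lemma}\label{nondeg}
Let $g$ satisfy $\Ric_g>0$ and \eqref{pinch}. Then the kernel of the linearisation of $\Ric$ at $g$ is $\R g$.
\end{lemma}

\begin{proof}
Put $h=\Ric_g$. The metric $g$ is a critical point of
\[
\mathcal S(g')=\int_M(S_{g'}-\tr_{g'}h)\,d\!\vol_{g'}.
\]
Given an endomorphism $L$, let $g_t=g((1+tL)\,\cdot\,,(1+tL)\,\cdot\,)$, and let $\mathcal H(L)$ be the coefficient of $t^2$ in $\mathcal S(g_t)$. Then $2\mathcal H(L)$ is the Hessian of $\mathcal S$ on $L+L^T$.

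Pull back $\nabla^g$ by $1+tL$. The result is a $g_t$-metric connection $D$ with $B=tB_1+O(t^2)$, where
\[
(\nabla_XL)Y-(\nabla_YL)X=B_1(X)\times Y-B_1(Y)\times X.
\]
In dimension three, $S_D\,d\!\vol_{g_t}$ is linear in the coframe $1+tL$. So~\eqref{conn} gives
\[
\mathcal H(L)=\int_M\big(2\sigma_2(B_1)-q(L)\big),
\]
where $q(L)$ is the coefficient of $t^2$ in $\det(1+tL)\tr_{g_t}h$. In an eigenbasis of $h$,
\[
q(L)=\sum_{\rm cyc}\Big(\lambda_jL_{jk}^2+\lambda_kL_{kj}^2+\mu_iL_{jk}L_{kj}+\tfrac12\mu_i(L_{jj}-L_{kk})^2\Big).
\]
We have $4\lambda_j\lambda_k-\mu_i^2=\sum_{\rm cyc}\mu_j\mu_k=P>0$ and $\sum\mu_i>0$. Hence $q(L)\ge0$, with equality only for scalar $L$.

If $L$ is symmetric, then $\tr B_1=0$. If $L=f+\chi\times$ for a function $f$ and a vector field $\chi$, then $B_1(X)=X\times\nabla f+\nabla_X\chi$. In particular, $\mathcal H(f)=2\int|\nabla f|^2$.

Now let $k$ lie in the kernel. Then $k$ is in the null space of the Hessian. Since $b_1(M)=0$, every vector field can be written as $\curl\chi-2\nabla f$ with $\dv\chi=0$. We can therefore choose $f$ and $\chi$ so that $B_1$ is symmetric and trace-free for $L=k+f+\chi\times$. Then
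\[
0\le\mathcal H(f)=\mathcal H(L)=-\int_M\big(|B_1|^2+q(L)\big).
\]
So $L$, and hence $k$, is scalar. Finally, $\mathcal H(k)=0$ shows that this scalar is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $0<c_0<\frac13\min S_T$. By Corollary~\ref{minP}, there is no admissible solution with $c\le c_0$. So Theorem~\ref{general} with $\tau=1/c_0$ proves existence.

For uniqueness, normalise solutions by $\vol_g(M)=1$. Consider an admissible solution $(g,0,c)$. The $g$-trace of $\Ric'_g(k)$ is a divergence, so $\Ric_g'(k)=\gamma T$ forces $\gamma=0$. By Lemma~\ref{nondeg}, the operator
\begin{equation}\label{op}
(k,\gamma)\mapsto\Big(\mathcal E'_g(k)+\eps k-\gamma T,\ \int_M\tr_gk\Big)
\end{equation}
is injective at $\eps=0$. It has Fredholm index zero, so it is invertible. The nearby normalised solutions therefore form an arc $(g(\eps),\eps,c(\eps))$. Differentiating~\eqref{eq} and integrating the trace, we find $\dot c(0)\int\tr_gT=3$. Thus $\dot c>0$ for small $\eps$.

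For small $\eps>0$, the fixed point $\eps g(\eps)$ of $\mathcal F_{c(\eps)}$ is nondegenerate. To see this, suppose $\mathcal E'(k)+\eps k=0$ at $g(\eps)$. Write $k=k_0+\beta g(\eps)$, with $\beta$ constant and $\int\tr k_0=0$. Invertibility of~\eqref{op} gives $(k_0,0)=\beta\eps(\dot g,\dot c)$. Hence $\beta=0$ and $k=0$.

We claim that this fixed point has index $+1$. The construction above applies to any metric $g$ as in Lemma~\ref{nondeg}, with $T=\Ric_g$, and the resulting index is locally constant in $g$. By Hamilton~\cite{H82}, the normalised Ricci flow preserves $\Ric>0$, does not increase $\max|\Ric|^2/S^2$, and converges smoothly to a metric of constant curvature. So we may assume that $g$ has constant positive curvature. At the corresponding fixed point,
\[
1-\mathcal F_c'=(1+\tfrac12\nabla^*\nabla)^{-1}(1+\tfrac12\Delta_L),
\]
and the Lichnerowicz Laplacian $\Delta_L$ is nonnegative. The linear homotopy from this operator to the identity consists of invertible operators. This proves the claim.

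By Theorem~\ref{cpt} and Lemma~\ref{large}, there are finitely many normalised admissible solutions with $\eps=0$, say $n$. By the same theorem, admissible fixed points can leave compact sets over a bounded range of $c$ only along the corresponding arcs, as $\eps\to0$. Hence, as $c$ increases, $i(c)$ changes only when arcs appear, and each arc adds $1$. Since $i(c_0)=0$ and $i(c)=1$ for large $c$, we conclude that $n=1$.
\end{proof}

\begin{remark}
The existence proof uses neither the Ricci flow nor any information on the topology of $M$, yet it produces a metric of positive Ricci curvature. That metric again satisfies the hypotheses of Theorem~\ref{main}. So Rubinstein's Ricci iteration~\cite{Ru}, $\Ric_{g_{j+1}}=g_j$, can be started at a multiple of $T$ and continued for all $j$.
\end{remark}

\section{Examples}

We conclude with three examples on $S^3$, where minimal spheres in our sense are embedded. The normal component of a Killing field along such a sphere is a Jacobi field of mean zero. If the sphere is stable, this component must vanish. Thus every Killing field is tangent to every stable minimal sphere.

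\begin{example}
A left-invariant metric $T$ on $\mathrm{SU}(2)$ has no stable minimal sphere. Hamilton~\cite{H84} solved~\eqref{PRC} for such $T$ among left-invariant metrics. If $S_T>0$, Theorem~\ref{main} adds uniqueness among all metrics satisfying~\eqref{pinch}. This applies, for instance, to Berger spheres with indefinite Ricci curvature and positive scalar curvature.
\end{example}

\begin{example}\label{ex_yes}
Let $T=dt^2+p(t)^2g_{S^2}$ be a smooth metric on $S^3$ with $S_T>0$. A stable minimal sphere must be a level set of $t$ on which $p_t=0$ and $p_{tt}\ge0$. So Theorem~\ref{main} applies whenever the only critical point of $p$ is a nondegenerate maximum. The function $p$ need not be concave.
\end{example}

\begin{example}\label{ex_no}
Choose $p$ equal to $1$ on an interval of length $7$ and equal to $2$ on another such interval. Join these by a slow increasing transition, and close up with concave caps that are round near the poles. Then $S_T>0$, and $T$ is a smooth limit of metrics from Example~\ref{ex_yes}. We claim that~\eqref{PRC} has no solution satisfying~\eqref{pinch}.

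Suppose $g$ is one. If $Y$ is a Killing field of $T$, then $\mathcal L_Yg$ lies in the kernel of $\Ric_g'$. By Lemma~\ref{nondeg}, it is a constant multiple of $g$, and hence zero. So $g=dr^2+f(r)^2g_{S^2}$, and $t$ is an increasing function of $r$. Equation~\eqref{PRC} reads
\[
-2f_{rr}/f=c\,t_r^2,\qquad1-f_r^2-ff_{rr}=cp^2.
\]
Put $y=ft_r$. Admissibility gives $0<y<2p$. Where $p$ is constant, harmonicity implies that $f^2t_r$ is constant. There we have $y_t=-f_r$ and, with $\kappa^2=c/2$,
\[
y_{tt}=\kappa^2y,\qquad y_t^2-\kappa^2y^2=1-cp^2.
\]
Centre the interval at $t=0$, and write $y=A\cosh\kappa t+B\sinh\kappa t$. The bounds at the endpoints give $|A|,|B|\le2p/\sinh(7\kappa/2)$. Therefore,
\[
|p^{-2}-c|=p^{-2}\kappa^2|A^2-B^2|\le\tfrac{16}{49}.
\]
This cannot hold for both $p=1$ and $p=2$, since $\frac{32}{49}<\frac34$.
\end{example}

Example~\ref{ex_no} shows that the hypothesis on stable spheres cannot be removed from Theorem~\ref{main}. The conclusion already fails at a boundary point of the class of metrics that the theorem covers.

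\begin{thebibliography}{99}

\bibitem{APZ} R.~M.~Arroyo, A.~Pulemotov, W.~Ziller, \emph{The prescribed Ricci curvature problem for naturally reductive metrics on compact Lie groups}, arXiv:2001.09441.

\bibitem{BW} P.~Baird, J.~C.~Wood, \emph{Harmonic morphisms between Riemannian manifolds}, Oxford University Press, 2003.

\bibitem{Ba} C.~B\"ar, \emph{Zero sets of solutions to semilinear elliptic systems of first order}, Invent. Math. 138 (1999).

\bibitem{BP} T.~Buttsworth, A.~Pulemotov, \emph{The prescribed Ricci curvature problem for homogeneous metrics}, arXiv:1911.08214.

\bibitem{CC} J.~Cheeger, T.~H.~Colding, \emph{On the structure of spaces with Ricci curvature bounded below.~I}, J. Differential Geom. 46 (1997).

\bibitem{De} E.~Delay, \emph{Inversion d'op\'erateurs de courbure au voisinage d'une m\'etrique Ricci parall\`ele}, arXiv:1404.1865.

\bibitem{D81} D.~DeTurck, \emph{Existence of metrics with prescribed Ricci curvature: local theory}, Invent. Math. 65 (1981).

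\bibitem{D85} D.~DeTurck, \emph{Prescribing positive Ricci curvature on compact manifolds}, Rend. Sem. Mat. Univ. Politec. Torino 43 (1985).

\bibitem{DK} D.~DeTurck, N.~Koiso, \emph{Uniqueness and non-existence of metrics with prescribed Ricci curvature}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).

\bibitem{H82} R.~S.~Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).

\bibitem{H84} R.~S.~Hamilton, \emph{The Ricci curvature equation}, in: Seminar on nonlinear partial differential equations, MSRI Publ. 2, Springer, 1984.

\bibitem{Ll} M.~Llarull, \emph{Sharp estimates and the Dirac operator}, Math. Ann. 310 (1998).

\bibitem{PZ} A.~Pulemotov, W.~Ziller, \emph{Palais--Smale sequences for the prescribed Ricci curvature functional}, arXiv:2309.08090.

\bibitem{Re} M.~Reiris, \emph{On Ricci curvature and volume growth in dimension three}, J. Differential Geom. 99 (2015); arXiv:1212.1317.

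\bibitem{Ru} Y.~A.~Rubinstein, \emph{Some discretizations of geometric evolution equations and the Ricci iteration on the space of K\"ahler metrics}, Adv. Math. 218 (2008).

\bibitem{SU} J.~Sacks, K.~Uhlenbeck, \emph{The existence of minimal immersions of 2-spheres}, Ann. of Math. 113 (1981).

\bibitem{Sa} J.~H.~Sampson, \emph{Some properties and applications of harmonic mappings}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem{SY78} R.~Schoen, S.-T.~Yau, \emph{On univalent harmonic maps between surfaces}, Invent. Math. 44 (1978).

\bibitem{SY82} R.~Schoen, S.-T.~Yau, \emph{Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature}, in: Seminar on Differential Geometry, Ann. of Math. Stud. 102, 1982.

\bibitem{Wi} E.~Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981).

\end{thebibliography}

\end{document}
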